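# Rigidity of blow-up rates near the ground state for the cubic Schrödinger equation in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study radial solutions of the focusing cubic Schrödinger equation in two dimensions with mass slightly above that of the ground state. Such a solution, if it blows up at a finite time $T$, is known either to obey the log-log law or to concentrate at least at the pseudo-conformal rate. We prove that for $H^2$ data of finite variance there is no third rate: if $\|\nabla u(t)\|_{L^2}$ is comparable to a monotone function and the log-log law fails, then $(T-t)\|\nabla u(t)\|_{L^2}$ has a finite positive limit. The proof computes the force that the radiation exerts on the bubble and shows that it has a sign.

## 1. Introduction

We consider the mass critical equation
$$i\partial_tu+\Delta u+|u|^2u=0,\qquad u(0)=u_0,\qquad x\in\mathbb R^2. \tag{1.1}$$
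Throughout, $\|\cdot\|$ is the $L^2$ norm. The flow conserves
$$M(u)=\|u\|^2,\qquad E(u)=\|\nabla u\|^2-\tfrac12\|u\|_{L^4}^4 .$$
The Cauchy problem is locally well-posed in $H^1$, and $\|\nabla u(t)\|\to\infty$ at a finite maximal time $T$. Higher regularity and spatial decay persist, and $\|xu(t)\|^2$ is a quadratic polynomial in $t$; see [Ca].

Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$. Solutions with $M(u)<M(Q)$ are global [W1]. At mass $M(Q)$, the only finite time blow-up solutions are the pseudo-conformal transforms of $e^{it}Q$ [Me]. We work just above this threshold:
$$M(u_0)<M(Q)+\alpha,\qquad 0<\alpha\ll1. \tag{1.2}$$

### 1.1. Main results

The starting point is the following theorem of Merle and Raphaël [MR1–MR4] and Raphaël [R].

**Theorem 1.1.** *Let $u_0\in H^1$ satisfy (1.2), and suppose $T<\infty$. Then, as $t\to T$, either*
$$\|\nabla u(t)\|=(1+o(1))\|\nabla Q\|\Big(\frac{\log|\log(T-t)|}{2\pi(T-t)}\Big)^{1/2}, \tag{1.3}$$
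*or, for some $c>0$,*
$$\|\nabla u(t)\|\ge \frac{c}{T-t}. \tag{1.4}$$

The solutions of Bourgain and Wang [BW] saturate (1.4). It is a long-standing problem to decide whether other rates occur under (1.2); see [MaR, §1.2] and the introduction of [MP]. We say that $u$ *has a rate* if $\|\nabla u(t)\|\simeq\psi(t)$ for some nondecreasing function $\psi$. Our main result determines all rates for regular radial data.

**Theorem 1.2 (Main Theorem).** *There is $\alpha>0$ with the following property. Let $u_0\in H^2$ be radial, with $|x|u_0\in L^2$. Assume (1.2) and $T<\infty$. Then exactly one of the following holds.*

**(a) Log-log rate.** *The law (1.3) holds.*

**(b) Pseudo-conformal rate.** *The limit $\lim_{t\to T}(T-t)\|\nabla u(t)\|$ exists in $(0,\infty)$. Moreover, $u(t)-e^{i\gamma(t)}\lambda(t)^{-1}Q(\cdot/\lambda(t))$ is bounded in $H^1$ for suitable $\lambda(t),\gamma(t)$.*

**(c) No rate.** $\displaystyle\limsup_{t\to T}\ \sup_{t'\le t}\frac{\|\nabla u(t')\|}{\|\nabla u(t)\|}=\infty.$

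Thus no such solution blows up like $(T-t)^{-\nu}$ with $\nu>1$, like $|\log(T-t)|/(T-t)$, or like $e^{1/(T-t)}$. There is a counterpart at infinite time.

**Corollary 1.3.** *Let $u_0\in H^2$ be radial, with $|x|^2u_0\in L^2$, and assume (1.2). If $T=\infty$ and $u$ has a rate, then $\sup_{t\ge0}\|\nabla u(t)\|<\infty$.*

**Remark 1.4 (Scope).** Cases (a) and (b) both occur in this class [R, BW, MRS]. We neither exclude nor construct solutions of type (c), whose norm drops by arbitrarily large factors on the way to blow-up. We make no claim about rough or non-radial data.

**Remark 1.5 (Spectral input).** Like Theorem 1.1, our proof uses the Spectral Property of Merle and Raphaël, recalled as Proposition 2.1. In dimension two it was established with numerical assistance in [FMR]. We need no further spectral assumption or computation.

### 1.2. Discussion of Theorem 1.2

**1.2.1. The force exerted by the radiation.** This paragraph is heuristic. A bubble of size $\lambda$ is a small obstacle for slowly varying radiation. In the plane, the radiation therefore behaves like $a\log|y|$ just outside the bubble, where $y=x/\lambda$. We find the effective law
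$$\lambda^3\lambda_{tt}\approx\tilde\eta-\frac{\pi}{\kappa}|a|^2,\qquad \kappa:=\tfrac14\|yQ\|^2, \tag{1.5}$$
where $\kappa\tilde\eta$ is a corrected mass deficit of the bubble. The deficit vanishes at time $T$. For regular data it is so nearly conserved that $\lambda$ is almost concave, and a positive concave function cannot reach zero with zero slope.

**1.2.2. Relationship with previous work.** Our strategy comes from the work of Jendrej, Lawrie and Rodriguez [JLR] on equivariant wave maps. They classify rates by isolating the leading interaction between the bubble and the radiation. They keep a simple ansatz and correct the modulation parameters until a one-sided differential inequality appears. Kim, Kwon and Oh [KKO] adapted the constructive part of that method to the Chern–Simons–Schrödinger equation.

In those works the radiation is prescribed, and it acts linearly on a static bubble. Here the radiation is unknown, and the bubble rotates with frequency $\lambda^{-2}$. The leading interaction is quadratic, and its sign appears after averaging in time.

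For (1.1), the log-log analysis began with Perelman's one-dimensional work [P]; see [KK] for a recent bound on the rate beyond (1.2). In the regime (1.4), the asymptotic profile belongs to $H^1$ [MR5]. The exact pseudo-conformal rate was known for particular families [BW, MRS], and in one dimension for those of [KS]. Martel and Raphaël [MaR] obtained the rate $|\log(T-t)|/(T-t)$ using several bubbles, hence outside (1.2). The closest analogue of Theorem 1.2 is the classification by Martel, Merle and Raphaël [MMR1] for the critical gKdV equation, where a decay assumption excludes the exotic rates of [MMR2].

We also borrow the local virial argument from [MR1, R] and the parameter $\eta$ from [MRS]. The smoothing norms of Section 4.3 are modelled on [KPV], and the envelopes on [T]. The finite rank damping in Section 2.4 is a device found in [NS], following Beceanu.

### 1.3. Outline of the proof

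In the rotating frame of the bubble, slowly varying radiation has time frequency close to $\pm1$. We call the other frequencies *fast*. Section 2 computes the force at frequency $\pm1$ and proves a resolvent estimate at fast frequencies. Section 3 derives a rigorous form of (1.5), with errors controlled by the fast part of the solution. Section 4 shows that the fast part comes only from incoming waves and higher order terms. The regularity of the data is used there to show that the incoming waves are weak. Section 5 integrates the resulting inequalities.

## 2. Preliminaries

### 2.1. Notation

All functions are radial. We write $F(z)=|z|^2z$, $\Lambda=1+y\cdot\nabla$, $\langle f,g\rangle=\operatorname{Re}\int f\bar g$, and $\langle y\rangle=(1+|y|^2)^{1/2}$. Set
$$w=e^{-|y|/8},\qquad\|f\|_w=\|wf\|,\qquad\|f\|_{\mathcal H}^2=\|\nabla f\|^2+\|f\|_w^2 .$$
Test functions are dense in $\mathcal H$. For $|y|\ge1$,
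$$|f(y)|^2\lesssim\log(2+|y|)\,\|f\|^2_{\mathcal H},\qquad |f(y)|^2\lesssim\|f\|\|\nabla f\|. \tag{2.1}$$
In particular, any other exponentially decaying weight gives an equivalent norm on $\mathcal H$. A *profile* is a smooth function which, like each of its derivatives, is $O(\langle y\rangle^Ce^{-|y|})$ for some $C$.

We put $D=i\partial_s$, so that $e^{-i\omega s}$ has frequency $\omega$. Plancherel's theorem and duality give the following fact.

**(M)** If a symbol $S(\omega)$ with values in operators between Hilbert spaces is bounded together with $l$ derivatives, then $S(D)$ is bounded on $L^2(\langle s-s_0\rangle^{-2l}ds)$, uniformly in $s_0$.

### 2.2. The linearized operator

Let $V\xi=Q^2(2\xi+\bar\xi)$ and $\mathcal L=-\Delta+1-V$. The radial kernel of $\mathcal L$ is $\mathbb R\, iQ$, and there is a real profile $\rho$ such that
$$\mathcal L(iQ)=0,\quad \mathcal L\Lambda Q=-2Q,\quad\mathcal L(i|y|^2Q)=-4i\Lambda Q,\quad\mathcal L\rho=-\tfrac14|y|^2Q;$$
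see [W2, Kw]. Consequently,
$$\lang Q,\Lambda Q\rangle=0,\qquad\langle|y|^2Q,\Lambda Q\rangle=-4\kappa,\qquad\langle Q,\rho\rangle=-\kappa/2. \tag{2.2}$$
Let $\mathsf P$ be the real-linear projection onto $\operatorname{span}_{\mathbb R}\{iQ,\Lambda Q,i|y|^2Q,\rho\}$ along the orthogonal complement of $\{Q,i\Lambda Q,|y|^2Q,i\rho\}$. It is well defined by (2.2). It commutes with $-i\mathcal L$, which is nilpotent on its range.

Define
$$H(\xi)=\|\nabla\xi\|^2+\int Q\,(y\cdot\nabla Q)\,(2|\xi|^2+\operatorname{Re}\xi^2).$$
For test functions, $H(\xi)=\langle\mathcal L\xi,\Lambda\xi\rangle$.

**Proposition 2.1 (Spectral Property [MR1, FMR]).** *For radial $\xi\in\mathcal H$,*
$$H(\xi)\ge c\|\xi\|_{\mathcal H}^2-C\big(\langle\xi,Q\rangle^2+\langle\xi,\Lambda Q\rangle^2+\langle\xi,i\Lambda Q\rangle^2+\langle\xi,i\Lambda^2Q\rangle^2\big).$$

A correction adapts this inequality to $\mathsf P$.

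**Lemma 2.2.** *There is a quadratic form $\mathcal C$, depending only on the pairings of $\xi$ with finitely many profiles, such that $\dot{\mathcal C}(\xi):=d\mathcal C(\xi)[-i\mathcal L\xi]$ satisfies*
$$H(\xi)-\dot{\mathcal C}(\xi)\ge c\|\xi\|_{\mathcal H}^2-C\|\mathsf P\xi\|^2 .$$

*Proof.* Choose $k(\xi)\in\operatorname{span}\{\Lambda Q,iQ\}$ so that $\xi'=\xi-k(\xi)$ is orthogonal to $\Lambda Q$ and $i\Lambda^2Q$. Set
$$2\mathcal C(\xi)=\langle i\xi,\Lambda\xi\rangle-\langle i\xi',\Lambda\xi'\rangle.$$
If $\dot\xi=-i\mathcal L\xi$, then $i(\dot\xi-k(\dot\xi))-\mathcal L\xi'$ lies in $\operatorname{span}\{Q,i\Lambda Q\}$, which is orthogonal to $\Lambda\xi'$. Hence $\dot{\mathcal C}(\xi)=H(\xi)-H(\xi')$.

Apply Proposition 2.1 to $\xi'$, whose pairings with $Q$ and $i\Lambda Q$ equal those of $\xi$. To recover the norm of $\xi$, use $k(\xi)=\mathsf P\xi-\mathsf P\xi'$. ∎

### 2.3. The force at the threshold

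The function $\xi=e^{-i\omega s}f_1+e^{i\omega s}\bar f_2$ solves $i\xi_s=\mathcal L\xi$ when
$$(-\Delta+1-\omega)f_1=Q^2(2f_1+f_2),\qquad(-\Delta+1+\omega)f_2=Q^2(f_1+2f_2). \tag{2.3}$$
Suppose $\omega=1$ and $\|f_j\|_w<\infty$. Then $f_2$ decays exponentially, and $f_1=a\log|y|+a'$ up to an exponentially decaying term.

**Lemma 2.3.** *For $\omega>0$, the system (2.3) has no nonzero exponentially decaying solution. For $\omega=1$, every nonzero solution with $\|f_j\|_w<\infty$ satisfies*
$$2\int Q\Lambda Q\,\big(|f_1|^2+|f_2|^2+\operatorname{Re}f_1\bar f_2\big)-2\|f_2\|^2=\pi|a|^2>0. \tag{2.4}$$

*Proof.* We may take $f_j$ real, and we set $a=0$ in the decaying case. Let $G=f_1^2+f_2^2+f_1f_2$. Multiplying (2.3) by $y\cdot\nabla f_j$ and integrating gives
$$\pi a^2+\int\big((1-\omega)f_1^2+(1+\omega)f_2^2\big)=2\int Q\Lambda Q\,G.$$
The first term is the boundary term at infinity. This proves the equality in (2.4).

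If $a=0$, we may also multiply by $f_j$. Subtracting the two identities gives
$$\|\nabla f_1\|^2+\|\nabla f_2\|^2+2\int Q(y\cdot\nabla Q)G=0.$$
The left side is the mean of $H(\xi(s))$ over a period. The mean of $\dot{\mathcal C}(\xi(s))$ also vanishes. Finally, $\mathsf P\xi(s)$ is a polynomial in $s$ and is periodic with mean zero, so it vanishes. Lemma 2.2 yields $\xi=0$. ∎

For arbitrary $A,B$, put
$$\mathfrak p(A,B)=2\int Q\Lambda Q\big(|A|^2+|B|^2+\operatorname{Re}A\bar B\big)-2\big\|(2-\Delta)^{-1}Q^2(A+2B)\big\|^2 .$$

**Lemma 2.4.** *Let $\|A\|_w+\|B\|_w<\infty$. Set $r_1=-\Delta A-Q^2(2A+B)$ and $r_2=(2-\Delta)B-Q^2(A+2B)$. Then*
$$\mathfrak p(A,B)\ge c(\|A\|_w^2+\|B\|_w^2)-C(\|r_1\|_w^2+\|r_2\|_w^2).$$

*Proof.* Otherwise there is a normalized sequence with $\|r_j\|_w\to0$ and $\limsup\mathfrak p\le0$. It is bounded in $H^2_{\rm loc}$. Along a subsequence, $A(0)$ converges, and $Q^2A,Q^2B$ converge in $\|\cdot\|_w$. We have $B=(2-\Delta)^{-1}(Q^2(A+2B)+r_2)$ and
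$$A(r)=A(0)+\int_0^r\log(r/r')\,\Delta A(r')\,r'dr'.$$
Both integral operators are bounded for $\|\cdot\|_w$; for the second, use $\sqrt{rr'}\log(r/r')\le r-r'$. So the sequence converges strongly to a nonzero solution of (2.3) with $\omega=1$ and $\mathfrak p\le0$. This contradicts (2.4). ∎

### 2.4. The resolvent away from the threshold

The radial kernels of $(-\Delta-k^2-i0)^{-1}$ and $(-\Delta+k^2)^{-1}$ satisfy
$$\big|\tfrac{i\pi}2J_0(kr_<)H_0^{(1)}(kr_>)\big|+\big|I_0(kr_<)K_0(kr_>)\big|\lesssim k^{-1}(rr')^{-1/2}. \tag{2.5}$$
Identify $\xi$ with $(\xi,\bar\xi)$, and extend $\tilde V=V+i\mathsf P$ complex-linearly to pairs. Away from the frequencies $\pm1$, the retarded solution of $(i\partial_s+\Delta-1)\xi=-\Phi$ is $R(D)\Phi$, where
$$R(\omega)=\operatorname{diag}\big((-\Delta+1-\omega-i0)^{-1},\ (-\Delta+1+\omega+i0)^{-1}\big).$$
Let $L^{2,l}$ have norm $\|\langle y\rangle^lf\|$.

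**Lemma 2.5.** *Fix $\delta>0$ and $l\ge1$. On $\{\operatorname{dist}(\omega,\{\pm1\})\ge\delta\}$, the operators*
$$R(\omega):L^{2,l+1}\to L^{2,-l-1},\qquad(1-R(\omega)\tilde V)^{-1}:L^{2,-l-1}\to L^{2,-l-1}$$
*are uniformly bounded together with $l$ derivatives.*

*Proof.* Each derivative of the kernels in (2.5) costs at most a factor $\langle r\rangle+\langle r'\rangle$. This proves the first claim. It also shows that $R(\omega)\tilde V$ is compact and tends to zero as $|\omega|\to\infty$. By the Fredholm alternative and symmetry, it remains to exclude a kernel for $\omega\ge0$.

A kernel element gives a periodic solution of $\xi_s=-i\mathcal L\xi-\mathsf P\xi$. Its projection solves a linear system whose only eigenvalue is $-1$, so $\mathsf P\xi=0$. Thus (2.3) holds. If $\omega=0$, then $\xi\in\ker\mathcal L\cap\ker\mathsf P=\{0\}$. If $0<\omega<1$, Lemma 2.3 applies.

If $\omega>1$, then $f_1$ is a multiple of $H_0^{(1)}(\sqrt{\omega-1}\,r)$ up to an exponentially decaying term. The second equation of (2.3) gives $\operatorname{Im}\int Q^2f_1\bar f_2=0$. By the first equation, the flux $r\operatorname{Im}(\bar f_1\partial_rf_1)$ tends to zero. So the multiple vanishes, and Lemma 2.3 applies again. ∎

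## 3. Modified modulation method

From now on, $u$ satisfies the hypotheses of Theorem 1.2, obeys (1.4), and has a rate. We must prove (b). Constants may depend on $u$, while $o_\alpha(1)$ is uniformly small with $\alpha$ once $t$ is close to $T$.

### 3.1. The modulation equations

Put $Q_\eta=Q+\eta\rho$. The variational characterization of $Q$, the implicit function theorem and (2.2) give, as in [MR1, R], $C^1$ parameters near $T$ such that
$$u(t,x)=\frac{e^{i\gamma}}{\lambda}e^{-ib|y|^2/4}(Q_\eta+\xi)(s,y),\qquad y=\frac x\lambda,\qquad\frac{ds}{dt}=\frac1{\lambda^2},\qquad\mathsf P\xi=0. \tag{3.1}$$
With $\varepsilon=e^{-ib|y|^2/4}\xi$, we have $\|\varepsilon\|_{H^1}+|b|+|\eta|=o_\alpha(1)$. Also $\lambda\simeq\|\nabla u\|^{-1}\lesssim T-t$, so $s\to\infty$. Define
$$n=\|\xi\|_w^2,\qquad q=n+|\eta|,\qquad m^2=\lambda^2+\|\nabla\varepsilon\|^2+q,$$
$$\mu=(\lambda_s/\lambda+b,\ \gamma_s-1,\ \beta+\eta,\ \eta_s),\qquad\beta=b_s+b^2-2b\mu_1 .$$
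Equation (1.1) becomes
$$i\xi_s=\mathcal L\xi+\mathcal E, \tag{3.2}$$
where
$$\begin{aligned}-\mathcal E={}&\big[F(Q_\eta+\xi)-F(Q_\eta)-V\xi\big]+\big[\Delta Q_\eta-Q_\eta+Q_\eta^3-\tfrac\eta4|y|^2Q_\eta\big]\\&+i\mu_4\rho+\big(-i\mu_1\Lambda-\mu_2+\tfrac{\mu_3}4|y|^2\big)(Q_\eta+\xi)-\tfrac\eta4|y|^2\xi .\end{aligned}$$
The second bracket is $\eta^2$ times a profile.

**Lemma 3.1.** *We have*
$$|\mu|\lesssim n+\eta^2,\qquad\|\mathcal E\|_w\lesssim mq^{1/2},\qquad|\mu_s|\lesssim q^{1/2}(1+\|w^2\xi_s\|), \tag{3.3}$$
$$\kappa\beta=-\kappa\eta+\int Q\Lambda Q\,(2|\xi|^2+\operatorname{Re}\xi^2)+O(mq), \tag{3.4}$$
$$\tfrac\kappa2\eta_s=\operatorname{Im}\int Q^2\xi^2+T_3(\xi,\xi,\xi)+\eta T_1(\xi)+O(m^2q), \tag{3.5}$$
$$\|w^3(\mathcal E-\mathcal E_2(\xi,\xi))\|_{L^1}\lesssim m^2q^{1/2}. \tag{3.6}$$
*Here $T_1,\mathcal E_2,T_3$ are fixed symmetric real-multilinear maps with*
$$|T_1(f)|\lesssim\|w^2f\|,\qquad\|\mathcal E_2(f_1,f_2)\|_{L^1}\lesssim\|w^2f_1\|\|w^2f_2\|,$$
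$$|T_3(f_1,f_2,f_3)|\lesssim\|w^2f_1\|\|w^2f_2\|_{L^4}\|w^2f_3\|_{L^4}.$$

*Proof.* The Gagliardo–Nirenberg inequality and (2.1) give
$$\|w^2\xi\|_{L^4}^2+\|F(\xi)\|_w\lesssim mn^{1/2},\qquad\|w^2F(\xi)\|\lesssim m^2n^{1/2},\qquad\|\Lambda\xi\|_w+\||y|^2\xi\|_w\lesssim m.$$
Since $\mathsf P\xi=0$, the function $\mathcal E$ is orthogonal to $iQ,\Lambda Q,i|y|^2Q,\rho$. This is a linear system for $\mu$. By (2.2), its matrix is a constant invertible matrix plus a term linear in $\eta$ and in pairings of $\xi$ with profiles. Its right side is a polynomial in $(\eta,\xi,\bar\xi)$, with terms of degree two and three, integrated against profiles.

Solving the system gives the bound on $\mu$, and then the bound on $\mathcal E$. Differentiating it gives the bound on $\mu_s$. Expanding the inverse matrix gives (3.4) from the row $\Lambda Q$ and (3.5) from the row $iQ$. For (3.6), let $\mathcal E_2$ collect $-Q(2|\xi|^2+\xi^2)$ and the terms in which the part of $\mu$ quadratic in $\xi$ multiplies a fixed profile. ∎

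### 3.2. Preliminary control of the parameters

**Proposition 3.2.** *We have*
$$|b|+m^2\lesssim\lambda,\qquad|\lambda_s|\lesssim\lambda^2,\qquad m^2\lesssim\lambda^2+q, \tag{3.7}$$
$$\int_{s_1}^{s_2}\frac{m^2}{\lambda}\,ds\lesssim1+\int_{s_1}^{s_2}\lambda\,ds\qquad(s_1<s_2). \tag{3.8}$$

*Proof.* Expand the energy, using $\langle\xi,Q\rangle=\langle\xi,i\Lambda Q\rangle=0$ and $\|\varepsilon\|_{L^4}^4\lesssim\|\varepsilon\|^2\|\nabla\varepsilon\|^2$. This gives
$$\lambda^2E(u)=\kappa(\eta+b^2)+\|\nabla\varepsilon\|^2-\int Q^2(2|\xi|^2+\operatorname{Re}\xi^2)+o_\alpha(1)(b^2+m^2).$$
Hence $m^2\lesssim\lambda^2+q$ and $m^2\lesssim\lambda^2+b^2+\|\varepsilon\|_{\mathcal H}^2$. Eliminating $\eta$ from (3.4), we obtain
$$\kappa\beta=\kappa b^2+H(\varepsilon)-\lambda^2E(u)+o_\alpha(1)(b^2+m^2).$$
Set $\tilde b=b-\mathcal C(\xi)/\kappa$. Since $\lambda(b/\lambda)_s=\beta+b\mu_1$, equations (3.2), (3.3) and Lemma 2.2 yield
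$$\lambda(\tilde b/\lambda)_s\ge c(b^2+m^2)-C\lambda^2. \tag{3.9}$$
Thus $\tilde b/\lambda$ increases whenever its absolute value exceeds a large constant $K$. In particular, it is bounded below.

Suppose $\tilde b/\lambda\ge K$ at some time, hence at all later times. Since $-\lambda_s/\lambda=\tilde b+O(m^2)$, inequality (3.9) gives $m^2\lesssim\tilde b_s+\tilde b^2$. For a suitable $C_1$, the function $\tilde\lambda=\lambda e^{-C_1\tilde b}$ then satisfies $-(\log\tilde\lambda)_s\ge\tilde b/2$. So $-\tilde\lambda_t\ge K/4$, which contradicts $\lambda\lesssim T-t$ for large $K$. We conclude that $|\tilde b|\lesssim\lambda$, and integrating (3.9) proves (3.8).

Now $|\lambda_s/\lambda|\lesssim\lambda+m^2$. By (3.8) and continuity, on $[s,s+c/\lambda(s)]$ we have $\lambda\simeq\lambda(s)$ and $\int m^2\lesssim\lambda(s)$. Equations (3.2) and (3.3) give $|q_s|\lesssim m^2$. Therefore $q\lesssim\lambda$, and (3.7) follows. ∎

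### 3.3. Time averages

By (3.7), $1/\lambda$ is Lipschitz in $s$. Hence $\lambda(s')\lesssim\langle s-s'\rangle\lambda(s)$ and $s^{-1}\lesssim\lambda(s)$. We extend $\xi$, $\eta$ and the other averaged quantities to $s\in\mathbb R$ using a cutoff equal to one for large $s$. In the averaged identities below, this costs $O(s^{-10})=O(\lambda^{10})$.

Choose an even function $K\simeq\langle s\rangle^{-40}$ of integral one, with Fourier support in $[-1,1]$. It suffices to convolve $\langle s\rangle^{-40}$ with a nonnegative band-limited Schwartz function. For $0<\delta<1/100$, define
$$f^*=\delta K(\delta\,\cdot)*f,\qquad f^\sharp=\langle\cdot\rangle^{-20}*|f|,\qquad\bar m(s)=\sup_{s'}\langle s-s'\rangle^{-1}m(s').$$
The average $*$ annihilates frequencies outside $[-\delta,\delta]$. Also $(\bar m^j|f|)^*\lesssim\bar m^jf^\sharp$ for $j\le20$.

Let $\chi$ be an even cutoff, equal to one on $[-1,1]$ and supported in $[-2,2]$. Put
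$$\Pi_0=\sum_\pm\chi\Big(\frac{D\pm1}{\delta}\Big),\qquad\Pi_1=\sum_\pm\chi\Big(\frac{D\pm1}{4\delta}\Big),\qquad h=\|\langle y\rangle^{-2}(1-\Pi_0)\xi\|_w^2 .$$
The function $h$ measures the fast part of $\xi$.

### 3.4. Sharp control of the parameters

**Proposition 3.3.** *Fix $\delta$ sufficiently small, and let $v=(b/\lambda)^*$. There is a function $\tilde\eta$ such that, for large $s$,*
$$|\eta-\tilde\eta|\lesssim(n+\eta^2)^\sharp+\lambda^{10}, \tag{3.10}$$
$$|\tilde\eta_s|\lesssim\bar m^2q^\sharp+h^\sharp+\lambda^{10}, \tag{3.11}$$
$$v_s\ge\lambda^{-1}(c\,n^*-\tilde\eta)-C\big(\lambda^{-1}\bar m\,q^\sharp+\lambda^{-2}h^\sharp+\lambda^9\big). \tag{3.12}$$

*Proof.* Write $\mathcal R$ for any quantity bounded by the right side of (3.11).

*Step 1: the correction.* Set $\chi_1=\chi(D/4\delta)$, $A=\chi_1(e^{is}\xi)$ and $B=\chi_1(e^{is}\bar\xi)$. Then $\Pi_1\xi=e^{-is}A+e^{is}\bar B$, and
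$$\begin{aligned}(-\Delta-i\partial_s)A&=Q^2(2A+B)-\chi_1(e^{is}\mathcal E),\\(2-\Delta+i\partial_s)B&=Q^2(A+2B)-\chi_1(e^{is}\bar{\mathcal E}).\end{aligned} \tag{3.13}$$
The second operator is invertible at frequencies $|\omega|\le8\delta$. Split $B=B_0+B_1$ according to the two terms on its right side, and define
$$\tilde\eta=\big(\eta-\tfrac2\kappa\|B_0\|^2\big)^*.$$
Since $|\eta-\eta^*|\lesssim(\eta_s)^\sharp$, estimate (3.10) follows from (3.3) and (M).

*Step 2: non-resonant terms.* A quadratic expression in $\Pi_0\xi$ has frequencies near $0$ and $\pm2$. It is therefore annihilated by $\Pi_1$ and by $\chi_1e^{is}$. The spatial kernel of $(2+\omega-\Delta)^{-1}$ remains in $L^2$ after multiplication by $e^{|y|}$. Thus (3.6) gives the bound on $B_1$ in
$$\big(\|w^3B_1\|^2+|\Pi_1\eta|^2\big)^*\lesssim\bar m^2h^\sharp+\bar m^4q^\sharp+\lambda^{20}. \tag{3.14}$$
The bound on $\Pi_1\eta=\partial_s^{-1}\Pi_1\eta_s$ follows in the same way from (3.5).

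A cubic expression in $\Pi_0\xi$ has frequencies near odd integers, so it is annihilated by $*$. Moreover, replacing $\xi$ by $\Pi_0\xi$ in $T_3$ costs at most $C\bar m\,h^{1/2}(\|\xi\|_w+\|\Pi_0\xi\|_w)$. Hence $T_3(\xi,\xi,\xi)^*=\mathcal R$.

Next, $|\eta T_1((1-\Pi_0)\xi)|\lesssim\eta^2+h$. By the frequency supports and (3.14),
$$(\eta\,T_1(\Pi_0\xi))^*=((\Pi_1\eta)\,T_1(\Pi_0\xi))^*=\mathcal R.$$

Finally, the product of $\Pi_0\xi$ with $(1-\Pi_1)\xi$, or with its conjugate, is annihilated by $*$. In the averaged quadratic terms of (3.4) and (3.5), we may therefore replace $\xi$ by $\Pi_1\xi$ with error $O(h^\sharp)$.

*Step 3: the mass deficit.* By Step 2 and (3.14),
$$\tfrac\kappa2\,(\eta^*)_s=2\Big(\operatorname{Im}\int Q^2A\bar B\Big)^*+\mathcal R=2\Big(\operatorname{Im}\int Q^2(A+2B)\bar B_0\Big)^*+\mathcal R .$$
The equation for $B_0$ shows that the last imaginary part equals $\frac12\partial_s\|B_0\|^2$. This proves (3.11).

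*Step 4: the force.* Averaging (3.4) gives
$$\kappa(\beta^*+\tilde\eta)=\Big(2\int Q\Lambda Q(|A|^2+|B|^2+\operatorname{Re}A\bar B)-2\|B_0\|^2\Big)^*+O(\bar mq^\sharp)+\mathcal R.$$
Let $N=(\|A\|_w^2+\|B\|_w^2)^*$. The functions $A,B,B_0$ have frequencies at most $8\delta$, and the averaging length is $1/\delta$. Bernstein's inequality therefore gives
$$\big(\|A_s\|_w^2+\|B_s\|_w^2+\|\partial_sB_0\|^2\big)^*\le C\delta^2N,$$
with $C$ independent of $\delta$.

Since $B_0=(2-\Delta)^{-1}(Q^2(A+2B)-i\partial_sB_0)$, the main term above is $\mathfrak p(A,B)^*+O(\delta N)$. Apply Lemma 2.4, (3.13) and (3.3), and fix $\delta$ small. We obtain
$$\beta^*+\tilde\eta\ge cN-C(\bar mq^\sharp+h^\sharp+\lambda^{10}).$$
Splitting the integral defining $\|(1-\Pi_1)\xi\|_w$ at $|y|=C|\log\lambda|$ shows that $n^*\lesssim N+\lambda^{-1}h^\sharp+\lambda^{10}$.

Lastly, $v_s=((\beta+b\mu_1)/\lambda)^*=\beta^*/\lambda+O(q^\sharp+\lambda^{10})$, because $1/\lambda$ is Lipschitz and $|\beta|+|\mu_1|\lesssim q$. This proves (3.12). ∎

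## 4. Estimates for the radiation

For $k\ge k_0$, let $t_k$ be the first time at which $\lambda=\lambda_k:=2^{-k}$. Put $J_k=[t_k,t_{k+1}]$ and $\tau_k=|J_k|$, and let $S_k$ be the corresponding interval in $s$. Since $u$ has a rate,
$$\lambda\simeq\lambda_k\quad\text{on }J_k.$$
Proposition 3.2 gives $\tau_k\gtrsim\lambda_k$, $|S_k|\gtrsim2^k$ and $\int_{S_k}m^2\lesssim\tau_k$. In particular, $\int^\infty m^2ds<\infty$. For the bounded functions $f$ that we average,
$$\int_{S_k}f^\sharp\lesssim\sum_j2^{-18|j-k|}\int_{S_j}|f|+\lambda_k^{18}. \tag{4.1}$$

The *envelope of type $(r,r')$* of a nonnegative sequence $(a_k)$ is
$$\hat a_k=1+\sup_j\vartheta(j-k)a_j,\qquad\vartheta(i)=\begin{cases}2^{ri},&i\le0,\\2^{-r'i},&i\ge0.\end{cases}$$
It is finite if $a_k\lesssim2^{r'k}$, and it satisfies $\vartheta(j-k)\hat a_j\le\hat a_k$. Taking suprema gives an absorption principle.

**(A)** Suppose $\hat a$ is finite and $a_k\le\frac12\hat a_k+d_k$ for large $k$, where $d_k\ge1$ and $\vartheta(j-k)d_j\le d_k$. Then $\hat a_k\lesssim d_k$.

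### 4.1. The fast part of the solution

Write (3.1) as $u=U+g$, where $U$ comes from $Q_\eta$ and $g$ from $\xi$. Then
$$(i\partial_t+\Delta)g=-F(g)-\Psi,\qquad\Psi=(i\partial_t+\Delta)U+F(U+g)-F(g).$$
The proof of Lemma 3.1 shows that
$$\Psi=\lambda^{-3}e^{i\gamma-ib|y|^2/4}(V\xi+e),\qquad\|w^{-2}e\|\lesssim mq^{1/2}. \tag{4.2}$$

Let $\mathcal D$ be the retarded inverse of $i\partial_t+\Delta$. Choose smooth cutoffs $\theta_j$, equal to one for $t\le t_j$ and zero for $t\ge t_{j+1}$, with $|\theta_j'|\lesssim2^j$. There is a free solution $g_L\in C(\mathbb R;H^2)$ such that
$$g=g_L-\mathcal D\big((1-\theta_{k_0})(F(g)+\Psi)\big)\qquad\text{for }t\ge t_{k_0+1}. \tag{4.3}$$
With $\Theta_k=\theta_{k+2}-\theta_{k_0}$, define the *incoming wave* and its fast local norm by
$$z_k=g_L-\mathcal D(\Theta_kF(g)),\qquad I_k=\lambda_k^{-2}\big\|\langle x/\lambda_k\rangle^{-1}\Pi^{(k)}z_k\big\|^2_{L^2_{t,x}}.$$
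Here $\Pi^{(k)}=1-\chi(\lambda_k^2D_t/c)$. We take $c=c(\delta,u)$ so small that its symbol equals one for $|\omega|\ge\delta\lambda(t)^{-2}$ and $t\in J_k$.

**Proposition 4.1.** *For each $0<\delta<1/100$ and all large $k$,*
$$\int_{S_k}h\lesssim_\delta\int_{S_k}\bar m^2q^\sharp+I_k+\lambda_k^8 .$$

*Proof.* Fix $s_\circ\in S_k$, and let $t_\circ,\lambda_\circ,\gamma_\circ$ be the values at $s_\circ$. We freeze the frame by setting
$$f^\circ(\sigma,y)=e^{-i\gamma_\circ-i\sigma}\lambda_\circ f(t_\circ+\lambda_\circ^2\sigma,\lambda_\circ y).$$
Let $G=(z_k-\mathcal D(\Theta_k\Psi))^\circ$ and $\Phi=\lambda_\circ^2(\Theta_k\Psi)^\circ$. Take $l=100$, and put
$$\Xi^2=(\bar m^2q^\sharp)(s_\circ)+\lambda_\circ^{10}+\big\|\langle\sigma\rangle^{-l}\langle y\rangle^{-1}(\Pi^{(k)}z_k)^\circ\big\|^2_{L^2_{\sigma,y}}.$$
It suffices to prove $\int_{|s-s_\circ|\le1}h\lesssim\Xi^2$ and then integrate in $s_\circ$.

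*Step 1: the freezing error.* In the window $|\sigma|\le\lambda_\circ^{-1/4}$ we have $G=g^\circ$. Thus
$$\xi(s,y)=(\mathcal TG)(s,y):=e^{i\phi}\varrho\,G(\sigma,\varrho y),\qquad\varrho=\lambda/\lambda_\circ .$$
By (3.3) and (3.7),
$$|\varrho-1|+|s-s_\circ-\sigma|+\Big|\frac{ds}{d\sigma}-1\Big|+\langle y\rangle^{-2}|\phi|\lesssim\lambda_\circ\langle\sigma\rangle^2. \tag{4.4}$$
Use (4.2) and $\mathsf P\xi=0$, and let the change of frame act on the profiles. In the window this gives
$$\|\langle y\rangle^{l+1}(\Phi-\tilde VG)\|\lesssim\langle\sigma\rangle^2mq^{1/2}.$$

On the support of $\Theta_k$, we have $1\lesssim\lambda/\lambda_\circ\lesssim1+\lambda_\circ|\sigma|$, since $|\lambda_t|\lesssim1$. For all $\sigma$, it follows that
$$\|\langle y\rangle^{l+1}\Phi\|\lesssim(1+\lambda_\circ|\sigma|)^{l-1},\qquad\|G\|\lesssim\lambda_\circ^{-2}.$$
With the weight $\langle\sigma\rangle^{-l}$, the complement of the window contributes $O(\lambda_\circ^{10})$, here and below. Hence
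$$\|\langle\sigma\rangle^{-l}\langle y\rangle^{l+1}(\Phi-\tilde VG)\|_{L^2_{\sigma,y}}\lesssim\Xi.$$

*Step 2: inversion.* Away from the frequencies $\pm1$,
$$(1-R(D)\tilde V)G=z_k^\circ+R(D)(\Phi-\tilde VG).$$
On the frequency support of $1-\Pi_0$, we may replace $z_k$ by $\Pi^{(k)}z_k$. Lemma 2.5 and (M) give, for $G_1=(1-\Pi_0)G$,
$$\|\langle\sigma\rangle^{-l}\langle y\rangle^{-l-1}G_1\|_{L^2_{\sigma,y}}\lesssim\Xi. \tag{4.5}$$

*Step 3: return to the moving frame.* Let $G_0=\Pi_0G$. In the window, $w(y)\simeq w(\varrho y)$ for $|y|\le\lambda_\circ^{-1/2}$, and larger $|y|$ contributes negligibly. There $(i\partial_\sigma+\Delta-1)G=-F(G)-\Phi$. Up to negligible errors, $G$, $F(G)$ and $\Phi$ are $O(q^{1/2})$ in $\|\cdot\|_w$.

Apply $\Pi_0$ to this equation. Since $\partial_\sigma\Pi_0$ has a Schwartz kernel and $\|\nabla f\|_w\lesssim\|f\|_w+\|\Delta f\|_w$, we obtain
$$\lambda_\circ\big\|\langle\sigma\rangle^{2-l}w\,(G_0,\partial_\sigma G_0,\nabla G_0)\big\|_{L^2_{\sigma,y}}\lesssim\Xi. \tag{4.6}$$
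In the window,
$$\xi-G_0(\cdot-s_\circ)=\mathcal TG_1+\big(\mathcal TG_0-G_0(\cdot-s_\circ)\big).$$
Estimate the first term by (4.5). For the second, interpolate linearly between the two frames and use (4.4) and (4.6). This gives
$$\big\|\langle s-s_\circ\rangle^{-l}\langle y\rangle^{-2}w\,(\xi-G_0(\cdot-s_\circ))\big\|_{L^2_{s,y}}\lesssim\Xi.$$
Finally apply $1-\Pi_0$, and use (M), (4.5) and $(1-\Pi_0)G_0=\Pi_0G_1$. ∎

### 4.2. Energy estimate for the radiation

**Proposition 4.2.** *We have $m\lesssim\lambda$. In particular, $\bar m\lesssim\lambda$, and $g$ is bounded in $H^1$.*

*Proof.* Let $a_k=\lambda_k^{-2}\sup_{S_k}m^2\lesssim2^k$, and let $W_k$ be its envelope of type $(0,2)$. This envelope is nondecreasing, and $\bar m^2\lesssim\lambda_k^2W_k$ on $S_k$. Suppose $W_k\to\infty$. We show that $a_k=o(W_k)$, which contradicts (A).

*Step 1: the fast part.* Split $z_k$ at spatial frequency $c'/\lambda_k$, with $c'$ small. For the upper part, use local smoothing, the dual Strichartz estimate and the Christ–Kiselev lemma [CK]. For the lower part, the symbol of $\Pi^{(k)}\mathcal D$ is $O(\lambda_k^2)$ and the free wave does not contribute. We obtain
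$$I_k\lesssim\lambda_k^2\Big(1+\|\Theta_k\nabla F(g)\|^2_{L^{4/3}_{t,x}}+\|\Theta_kF(g)\|^2_{L^2_{t,x}}\Big).$$
The mass of $g$ is bounded, so $\|\nabla F(g)\|_{L^{4/3}}\lesssim\|\nabla g\|^{5/2}$ and $\|F(g)\|\lesssim\|\nabla g\|^2$. On the support of $\Theta_k$, $\|\nabla g\|^2\lesssim W_k$. Also $\int^T\|\nabla g\|^2dt\le\int^\infty m^2ds<\infty$.

Splitting the time integrals at a fixed time close to $T$ gives $I_k=o(\lambda_k^2W_k)$. By Proposition 4.1, for every $\delta$,
$$\int_{S_k}h=o(\lambda_k^2W_k). \tag{4.7}$$

*Step 2: the local norm.* We claim that $\sup_{S_k}n=o(\lambda_k^2W_k)$. Otherwise, along a subsequence, there are $s_k\in S_k$ for which the functions $\xi(s_k+\cdot)/(\lambda_kW_k^{1/2})$ stay away from zero in $\|\cdot\|_w$ at time $0$.

By (2.1), (3.2) and Rellich's theorem, a further subsequence converges in $\|\cdot\|_w$, locally uniformly in time. The limit $\xi_\infty\in L^\infty(\mathbb R;\mathcal H)$ is a nonzero solution of $i\xi_s=\mathcal L\xi$. The sequence is $O(\langle s\rangle)$ in $\|\cdot\|_w$, so (4.7) gives $(1-\Pi_0)\xi_\infty=0$ for every $\delta$.

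A bounded function with spectrum in $\{\pm1\}$ has the form $e^{-is}f_1+e^{is}\bar f_2$. Since $\nabla f_1\in L^2$, its logarithmic coefficient vanishes. This contradicts Lemma 2.3.

*Step 3: the mass deficit.* By (3.11), (4.1) and (4.7), the oscillation of $\tilde\eta$ on $S_k$ is $o(\lambda_k^2W_k)$. By (3.8) and (3.10), the mean of $|\tilde\eta|$ on a subinterval of length $c/\lambda_k$ is $O(\lambda_k^2)$. Hence $\sup_{S_k}|\tilde\eta|=o(\lambda_k^2W_k)$.

Step 2 and (3.10) give the same bound for $q$. By (3.7), $a_k=o(W_k)$. ∎

### 4.3. Regularity of the incoming wave

Fix $\delta$ as in Proposition 3.3. Let
$$p_k=\lambda_k^{-2}\int_{S_k}q\lesssim4^k,$$
and let $\hat p_k$ be the envelope of type $(\frac14,2)$. The next estimate is where $H^2$ regularity and finite variance are needed.

**Proposition 4.3.** *We have $\int_{S_k}h^\sharp\lesssim\lambda_k^4\,\hat p_k$.*

*Proof.* By (4.1) and Propositions 4.1 and 4.2, it suffices to prove $I_k\lesssim\lambda_k^4\hat p_k$. Define
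$$\|f\|_X=\sup_{r>0}r^{1/2}\|f(\cdot,r)\|_{L^2_t},\qquad\|f\|_Y=\int_0^\infty\|f(\cdot,r)\|_{L^2_t}\,r^{1/2}dr.$$
Plancherel's theorem in $t$, the bound $|J_0(r)|\lesssim r^{-1/2}$ and (2.5) give
$$\||D_t|^{1/4}e^{it\Delta}f\|_X\lesssim\|f\|,\qquad\||D_t|^{1/2}\mathcal Df\|_X\lesssim\|f\|_Y. \tag{4.8}$$

Both $\|g\|_{H^1}$ and $\|xg\|$ are bounded. Thus $|g|^2\lesssim\log(2/r)$ for $r\le1$, and $|g|^2\lesssim r^{-2}$ for $r\ge1$. In particular,
$$\int_0^\infty\sup_t|g(t,r)|^2\,dr\lesssim1. \tag{4.9}$$

Let $X_k$ be the $X$ norm of $\partial_tg$ over $[t_{k_0},t_{k+3}]$. It is finite. Indeed, $\partial_tu$ solves a Schrödinger equation there with $L^2$ data and an $L^1_tL^2_x$ source, and low spatial frequencies are controlled by the radial Sobolev inequality. From (4.8) and (4.9),
$$I_k\lesssim\lambda_k^{-1}\|\Pi^{(k)}z_k\|_X^2\lesssim\lambda_k^4\|g_L\|_{H^2}^2+\lambda_k^5\|\partial_t(\Theta_kF(g))\|_Y^2\lesssim\lambda_k^4+\lambda_k^5X_k^2. \tag{4.10}$$

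It remains to bound $X_k$. All norms are now taken over $t\le t_{k+3}$. Reflecting a source evenly about $t_{k+3}$ does not change the retarded solution before that time. So (4.8) gives
$$\|\partial_t\mathcal Df\|_X\lesssim\|f\|_Y^{1/2}\|\partial_tf\|_Y^{1/2}. \tag{4.11}$$

Put $\varphi_j=\theta_j-\theta_{j-1}$ and $P_j=p_{j-1}+p_j$. On the support of $\varphi_j$, Cauchy–Schwarz gives
$$\|\lambda^{-3}f(s,y)\|_Y\lesssim\lambda_j^{-1/2}\|\langle y\rangle f\|_{L^2_{s,y}}.$$
We claim that
$$\|\varphi_j\Psi\|_Y\lesssim(\lambda_jP_j)^{1/2},\qquad\|\partial_t(\varphi_j\Psi)\|_Y\lesssim\lambda_j^{-1}X_k+\lambda_j^{-3/2}P_j^{1/2}. \tag{4.12}$$
The first bound follows from (4.2), and it also controls the term containing $\varphi_j'$.

For the second bound, the time derivative of $F(U+g)-F(U)-F(g)$ is
$$O\big((|U|^2+|U||g|)|\partial_tg|+(|U||g|+|g|^2)|\partial_tU|\big).$$
On the support of $\varphi_j$ we have $\int\sup_t(|U|^2+|U||g|)\,dr\lesssim\lambda_j^{-1}$, and $|\partial_tU|\lesssim\lambda^{-3}\langle y\rangle^Ce^{-|y|}$. These terms therefore obey (4.12).

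The remaining part of $\Psi$ is $(i\partial_t+\Delta)U+F(U)$. Its time derivative is bounded by $C\lambda^{-5}(q+|\mu_s|)e^{-|y|/2}$. Differentiating the definition of $\xi$ gives
$$\|w^2\xi_s\|\lesssim1+\lambda^2\|w(x/\lambda)^2\partial_tg\|.$$
Hence (3.3) yields $\|\varphi_j\mu_s\|_{L^2_s}\lesssim\lambda_jP_j^{1/2}+\lambda_j^{3/2}X_k$. This completes the proof of (4.12).

Now apply (4.11) to each piece of (4.3). With $\Sigma_k=1+\sum_{j\le k+3}(2^jP_j)^{1/4}$, we obtain
$$X_k\lesssim\Sigma_kX_k^{1/2}+\Sigma_k^2.$$
Therefore $X_k^2\lesssim\Sigma_k^4\lesssim2^k\hat p_k$. Inserting this in (4.10) finishes the proof. ∎

## 5. Classification of the blow-up rate

By Proposition 4.2, $|(b/\lambda)_s|\lesssim\lambda$. Thus the bounded function $v=(b/\lambda)^*$ satisfies
$$\lambda_t=-v+O(\lambda). \tag{5.1}$$
Let $v_k=\lambda_k^{-1}\sup_{J_k}|v|\lesssim2^k$, and let $\hat v_k$ be the envelope of type $(\frac14,1)$. The sequence $\lambda_k\hat v_k$ is nonincreasing.

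### 5.1. Almost monotonicity of the collapse speed

**Lemma 5.1.** *For large $k$, $t\in J_k$ and $t<t'<T$,*
$$v(t')\ge v(t)-C(t'-t+\lambda_k)\,\lambda_k\hat v_k . \tag{5.2}$$

*Proof.* By (3.10), $\tilde\eta\to0$. Integrate (3.11) from infinity and use Proposition 4.3 to obtain
$$\sup_{S_k}|\tilde\eta|\lesssim\sum_{j\ge k}\lambda_j^4\hat p_j\lesssim\lambda_k^4\hat p_k. \tag{5.3}$$
The error in (3.12) has integral $O(\lambda_k^2\hat p_k)$ over $S_k$. Also $\int_{S_k}n\lesssim\int_{S_k}n^*$. Integrating (3.12) over $S_k$ therefore gives
$$\lambda_k^{-2}\int_{S_k}n\lesssim v_k+(\tau_k+\lambda_k)\hat p_k .$$
Combine this with (3.10), (4.1) and (5.3), and recall that $\tau_k\to0$. We find $p_k\le C\hat v_k+o(1)\hat p_k$. Principle (A) gives
$$\hat p_k\lesssim\hat v_k.$$

Now discard $n^*\ge0$ in (3.12), and integrate from $t$ to $t'$. On $J_j$ with $j\ge k$, estimate (5.3) gives $\lambda^{-3}|\tilde\eta|\lesssim\lambda_j\hat v_j\le\lambda_k\hat v_k$. The remaining errors sum to at most $C\sum_{j\ge k}\lambda_j^2\hat v_j\lesssim\lambda_k^2\hat v_k$. ∎

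### 5.2. Proof of Theorem 1.2

The three alternatives are mutually exclusive. Suppose that (a) and (c) fail. Then (1.4) holds by Theorem 1.1, and $u$ has a rate, so all the preceding estimates apply.

Since $\lambda_k\hat v_k$ is bounded, (5.2) gives $\liminf v\ge\limsup v$. So $v$ has a limit $v_\infty$, and (5.1) yields
$$\frac{\lambda(t)}{T-t}\longrightarrow v_\infty\ge0.$$

Suppose $v_\infty=0$. Letting $t'\to T$ in (5.2), we obtain
$$v\le o(1)\,\lambda_k\hat v_k\quad\text{on }J_k. \tag{5.4}$$

To bound the negative part, suppose $v(t')=-a\lambda_k$ for some $t'\in J_k$, with $a$ larger than a fixed constant. By the definition of $t_k$, we have $\lambda_t(t_k)\le0$, so $v(t_k)\ge-C\lambda_k$. There is therefore a last time $t\in[t_k,t']$ at which $v(t)=-a\lambda_k/2$.

On $[t,t']$, equation (5.1) gives $\lambda_t\ge a\lambda_k/4$. Since $\lambda\simeq\lambda_k$ on $J_k$, it follows that $t'-t\lesssim1/a$. Then (5.2) gives $a\lesssim(a^{-1}+\lambda_k)\hat v_k$, and hence
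$$a\lesssim\hat v_k^{1/2}+\lambda_k\hat v_k.$$

Together with (5.4), this shows that $v_k\le\frac12\hat v_k+C$ for large $k$. By (A), the sequence $v_k$ is bounded. Equation (5.1) now gives $|\lambda_t|\lesssim\lambda$, which is incompatible with $\lambda\to0$ in finite time. Therefore $v_\infty>0$.

Finally, $|b|+|\eta|+\|\nabla\varepsilon\|\lesssim\lambda$. So $u-e^{i\gamma}\lambda^{-1}Q(\cdot/\lambda)$ is bounded in $H^1$, and
$$(T-t)\|\nabla u(t)\|\longrightarrow\frac{\|\nabla Q\|}{v_\infty}.$$
This is (b). ∎

### 5.3. Proof of Corollary 1.3

If $\|\nabla u(t)\|$ is unbounded, then it tends to infinity, because $u$ has a rate. For $\tau=-1/t\in[-1,0)$, set
$$\tilde u(\tau,x)=|\tau|^{-1}e^{i|x|^2/(4\tau)}u(-1/\tau,\,x/|\tau|).$$
This is a radial $H^2$ solution of (1.1), with finite variance and the same mass as $u$. Since $\|xu(t)\|\lesssim t$,
$$\|\nabla\tilde u(\tau)\|=\tfrac12\|(x+2it\nabla)u(t)\|=t\|\nabla u(t)\|+O(t).$$
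Thus $\tilde u$ blows up at $\tau=0$, has a rate, and satisfies $|\tau|\|\nabla\tilde u(\tau)\|\to\infty$. This contradicts Theorem 1.2. ∎

## References

[BW] J. Bourgain, W. Wang, *Construction of blowup solutions for the nonlinear Schrödinger equation with critical nonlinearity*, Ann. Scuola Norm. Sup. Pisa 25 (1997).

[Ca] T. Cazenave, *Semilinear Schrödinger equations*, Courant Lecture Notes 10, 2003.

[CK] M. Christ, A. Kiselev, *Maximal functions associated to filtrations*, J. Funct. Anal. 179 (2001).

[FMR] G. Fibich, F. Merle, P. Raphaël, *Proof of a spectral property related to the singularity formation for the $L^2$ critical nonlinear Schrödinger equation*, Phys. D 220 (2006).

[JLR] J. Jendrej, A. Lawrie, C. Rodriguez, *Dynamics of bubbling wave maps with prescribed radiation*, arXiv:1908.08512.

[KPV] C. Kenig, G. Ponce, L. Vega, *Small solutions to nonlinear Schrödinger equations*, Ann. Inst. H. Poincaré Anal. Non Linéaire 10 (1993).

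[KKO] K. Kim, S. Kwon, S.-J. Oh, *Blow-up dynamics for radial self-dual Chern–Simons–Schrödinger equation with prescribed asymptotic profile*, arXiv:2409.13274.

[KS] J. Krieger, W. Schlag, *Non-generic blow-up solutions for the critical focusing NLS in 1-D*, J. Eur. Math. Soc. 11 (2009).

[KK] B. Kwak, S. Kwon, *A universal bound on the blow-up rate for the focusing mass-critical nonlinear Schrödinger equation*, arXiv:2602.21968.

[Kw] M. K. Kwong, *Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\mathbb R^n$*, Arch. Rational Mech. Anal. 105 (1989).

[MMR1] Y. Martel, F. Merle, P. Raphaël, *Blow up for the critical generalized Korteweg–de Vries equation I: dynamics near the soliton*, Acta Math. 212 (2014).

[MMR2] Y. Martel, F. Merle, P. Raphaël, *Blow up for the critical gKdV equation III: exotic regimes*, arXiv:1209.2510.

[MP] Y. Martel, D. Pilod, *Finite point blowup for the critical generalized Korteweg–de Vries equation*, arXiv:2107.00268.

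[MaR] Y. Martel, P. Raphaël, *Strongly interacting blow up bubbles for the mass critical NLS*, arXiv:1512.00900.

[Me] F. Merle, *Determination of blow-up solutions with minimal mass for nonlinear Schrödinger equations with critical power*, Duke Math. J. 69 (1993).

[MR1] F. Merle, P. Raphaël, *The blow-up dynamic and upper bound on the blow-up rate for critical nonlinear Schrödinger equation*, Ann. of Math. 161 (2005).

[MR2] F. Merle, P. Raphaël, *Sharp upper bound on the blow-up rate for the critical nonlinear Schrödinger equation*, Geom. Funct. Anal. 13 (2003).

[MR3] F. Merle, P. Raphaël, *On universality of blow-up profile for $L^2$ critical nonlinear Schrödinger equation*, Invent. Math. 156 (2004).

[MR4] F. Merle, P. Raphaël, *On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schrödinger equation*, J. Amer. Math. Soc. 19 (2006).

[MR5] F. Merle, P. Raphaël, *Profiles and quantization of the blow up mass for critical nonlinear Schrödinger equation*, Comm. Math. Phys. 253 (2005).

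[MRS] F. Merle, P. Raphaël, J. Szeftel, *The instability of Bourgain–Wang solutions for the $L^2$ critical NLS*, arXiv:1010.5168.

[NS] K. Nakanishi, W. Schlag, *Global dynamics above the ground state energy for the cubic NLS equation in 3D*, Calc. Var. Partial Differential Equations 44 (2012).

[P] G. Perelman, *On the formation of singularities in solutions of the critical nonlinear Schrödinger equation*, Ann. Henri Poincaré 2 (2001).

[R] P. Raphaël, *Stability of the log-log bound for blow up solutions to the critical non linear Schrödinger equation*, Math. Ann. 331 (2005).

[T] T. Tao, *Global regularity of wave maps II. Small energy in two dimensions*, Comm. Math. Phys. 224 (2001).

[W1] M. I. Weinstein, *Nonlinear Schrödinger equations and sharp interpolation estimates*, Comm. Math. Phys. 87 (1983).

[W2] M. I. Weinstein, *Modulational stability of ground states of nonlinear Schrödinger equations*, SIAM J. Math. Anal. 16 (1985).
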